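\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\HH}{\mathbb H}
\newcommand{\La}{\Lambda}\newcommand{\cC}{\mathcal C}
\newcommand{\MM}{\mathcal M^k_g}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\setlist[enumerate]{label=(\roman*)}

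\title[Polyhedrality of cones of special cycles]{Polyhedrality of cones of special cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be the $b$-dimensional orthogonal Shimura variety of an even unimodular lattice. We prove that the special cycles of codimension $g$ span a polyhedral cone in the Chow group of $X$ if $g\le6$ and $b>4g-2$. The case $g=2$ is a conjecture of Zuffetti. The bound $6$ is optimal: for every odd $g\ge7$, and for every sufficiently large even $g$, the cone is not polyhedral once $b$ is large. We also obtain polyhedrality up to codimension $5$ on the moduli spaces of quasi-polarized K3 surfaces. The proofs rest on the behavior of Siegel series near degenerate $p$-adic quadratic forms.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Orthogonal Shimura varieties carry in every codimension an infinite family of effective cycles, the special cycles of Kudla \cite{Ku}. Their classes span a finite-dimensional subspace of the Chow group \cite{BR}. This paper asks whether finitely many of them suffice to write all the others with \emph{non-negative} coefficients.

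Let $L$ be an even unimodular lattice of signature $(b,2)$, with $b>2$, and let $X$ be the quotient of its Hermitian domain by a subgroup of finite index in $\mathrm O^+(L)$. Every positive definite half-integral $g\times g$ matrix $T$ defines a special cycle $Z(T)$ of codimension $g$ on $X$.

\begin{defi}
The \emph{cone of special cycles of codimension $g$} is
\[
\cC^g_X=\langle\{Z(T)\}:T>0\rangle_{\QQ_{\ge0}}\subset\CH^g(X)\otimes\QQ .
\]
A cone is \emph{polyhedral} if it is finitely generated.
\end{defi}

Bruinier and M\"oller \cite{BM} proved that $\cC^1_X$ is polyhedral, for a larger class of lattices; see \cite{BBFW} for explicit generators. Zuffetti \cite{Z1} showed that the rays of codimension $2$ special cycles may have infinitely many limits, and that these limits span a polyhedral cone. He verified by computer that $\cC^2_X$ itself is polyhedral for $b\le74$, and proposed the following.

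\begin{conj}[Zuffetti]\label{conj}
The cone $\cC^2_X$ is polyhedral for every $b>2$.
\end{conj}

In higher codimension, some limit rays in cohomology were found in \cite{Z2}. Our main result proves the conjecture and locates the first codimension in which it fails.

\begin{thm}\label{main}
Let $X$ be as above.
\begin{enumerate}
\item If $g\le6$ and $b>4g-2$, then $\cC^g_X$ is generated by finitely many special cycles. In particular, Conjecture~\ref{conj} holds.
\item Let $g\ge7$ be odd, or even and sufficiently large. If $b$ is large enough in terms of $g$, then $\cC^g_X$ is not polyhedral, and the real cone it spans is not closed. For odd $g$, the closure has infinitely many extremal rays.
\end{enumerate}
\end{thm}

The method also applies to some lattices which are not unimodular. The following is a special case of Theorem~\ref{general}.

\begin{thm}\label{K3}
On the moduli space of quasi-polarized K3 surfaces of any degree, the cone of special cycles of codimension $g$ is polyhedral for every $g\le5$.
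\end{thm}

Theorem~\ref{main} leaves open finitely many even values $g\ge8$, and its bounds in (ii) are not made explicit. In (i), the condition $b>4g-2$ excludes only $b=10$ with $g\ge3$, and $b=18$ with $g\ge5$.

As in \cite{BM,Z1}, we pass to modular forms. Let $\MM$ be the space of Siegel modular forms of even weight $k$ for $\Sp_{2g}(\ZZ)$ with real Fourier coefficients $c_T(F)$, and let $E\in\MM$ be the Siegel Eisenstein series. The \emph{modular cone} $\cC^g_k$ is generated by the functionals $c_T$ with $T>0$. By \cite{BR}, for $k=1+b/2$ there is a linear map
\begin{equation}\label{psi}
\psi_X\colon(\MM)^*\longrightarrow\CH^g(X)\otimes\RR,\qquad c_T\longmapsto\{Z(T)\}\cdot\{\omega^*\}^{g-\rk T},
\end{equation}
where $\omega$ is the Hodge bundle. It maps $\cC^g_k$ onto $\cC^g_X$.

\begin{thm}\label{modular}
Let $k>2g$ be even.
\begin{enumerate}
\item Let $g\le6$. If $F\in\MM$ satisfies $c_T(F)/c_T(E)\ge0$ for all $T>0$, then the non-zero values of this ratio are bounded away from $0$. The cone $\cC^g_k$ is polyhedral.
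\item Let $g\ge7$ be odd, or even and sufficiently large. For $k$ large enough, there is $F\in\MM$ such that the ratios $c_T(F)/c_T(E)$, for $T>0$, are all positive and have infimum $0$. The real cone spanned by $\cC^g_k$ is not closed. For odd $g$, its closure is not polyhedral.
\end{enumerate}
\end{thm}

For $g=2$, part (i) contains the conjecture of \cite{Z1} on the modular cone. It gives a Sturm bound for non-negativity in the sense of Jenkins and Rouse \cite{JR}, who studied elliptic modular forms and observed that no such bound exists in weight $2$ and level $22$.

The proof goes as follows. After the preliminaries of Section~\ref{sec2}, we show in Section~\ref{sec3} that the limits of the normalized functionals $c_T$ are combinations of Siegel series. These are continuous functions of a $p$-adic quadratic form, but they need not be locally constant at degenerate forms. In Section~\ref{sec4} we prove that for $g\le6$ a non-negative combination nevertheless has an \emph{open} zero set, and in Section~\ref{sec5} we deduce polyhedrality. The only obstruction comes from isotropic quadratic spaces whose anisotropic kernel has dimension $4$. The smallest such space has dimension $6$, and it first occurs for $g=7$. In Section~\ref{sec6} we turn this obstruction into a modular form. Sections~\ref{sec7} and~\ref{sec8} contain the applications to cycles.

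\section{Siegel modular forms and Siegel series}\label{sec2}

Throughout, $k>2g$ is even, $e(A)=\exp(2\pi i\tr A)$ and $\rho_n=k-(n+1)/2$.

\subsection{Lattices and Fourier coefficients}
A \emph{lattice} over $\ZZ$ or $\ZZ_p$ is a free module $\La$ of finite rank with a possibly degenerate quadratic form $q$ on $\La_\QQ=\La\otimes\QQ$. We put $(x,y)=q(x+y)-q(x)-q(y)$. In a basis, $q(x)=x^tTx$, and we write $\det\La=\det T$. The lattice is \emph{even} if $T$ is half-integral. \emph{Overlattices} are always even and of finite index. A non-degenerate lattice has finitely many of them.

If $\La$ is even, positive semi-definite and of rank $n\le g$, we write $c_\La$ for $c_{\diag(T,0)}$. It depends only on the isometry class of $\La$ modulo its radical. We put $c_\La=0$ if $\La$ is not even. Recall Siegel's integral \cite[\S6]{Kl}: for real $T>0$ and $\im W\ge0$,
\begin{equation}\label{siegel}
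\int_{\Sym_n(\RR)}\frac{e(-TZ)}{\det(Z+W)^{k}}\,d\re Z=\varpi_n\det(T)^{\rho_n}e(TW),\qquad
\varpi_n=\frac{(-2\pi i)^{nk}}{2^{n(n-1)/2}\,\Gamma_n(k)},
\end{equation}
where $\Gamma_n$ is the Siegel gamma function. For $\La$ positive definite of rank $n$ we normalize
\[
a_\La=a_T=c_\La\big/\big(\varpi_n\det(\La)^{\rho_n}\big).
\]

\subsection{Siegel series}
Let $\psi$ be the standard character of $\QQ_p/\ZZ_p$. For $R\in\Sym_n(\QQ_p)$, let $\nu(R)^{-1}$ be the volume of $\{v\in\ZZ_p^n:Rv\in\ZZ_p^n\}$. The Siegel series of a lattice of rank $n<k-1$ is
\[
\alpha_p(\La)=\int_{\Sym_n(\QQ_p)}\nu(R)^{-k}\psi(\tr RT)\,dR .
\]
It vanishes unless $\La$ is even. For even $\La$ over $\ZZ$, the product $\alpha=\prod_p\alpha_p$ is an absolutely convergent sum over $\Sym_n(\QQ/\ZZ)$, and $a_\La(E)=\alpha(\La)$ by Siegel's formula. In particular $\alpha(\La)\to1$ uniformly as $k\to\infty$.

Let $U$ be the hyperbolic plane and $H=U^k\otimes\ZZ_p$. The \emph{moment map} sends $x\in\Hom(\ZZ_p^n,H)$ to the form $q\circ x$. The image of the Haar probability measure under this map has Fourier coefficients $\nu(R)^{-k}$, so $\alpha_p$ is its continuous density. The moment map is a submersion at every injective $x$. Every even $\La$ embeds primitively in $\La\oplus\La^*$ with the form $q(v)+\xi(v)$, which is isometric to $U^n$. Hence $\alpha_p>0$ on even lattices. By compactness, $\alpha$ and its partial Euler products lie between two positive constants.

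Let $\La$ be even of rank $n$. For non-degenerate even lattices $N\subset\La_\QQ$, define $\alpha_p(\La;N)$ by M\"obius inversion over overlattices:
\begin{equation}\label{mob}
\sum_{N'\supseteq N}\alpha_p(\La;N')=[\La+N:\La]^{\,n+1-2k}\,\alpha_p(\La+N).
\end{equation}
The right-hand side is the density of those $x\colon\La\to H$ with $x(N)\subset H$. Thus $\alpha_p(\La;N)\ge0$ is the density of those with $x^{-1}(H)\cap N_\QQ=N$, and
\begin{equation}\label{pos}
\alpha_p(\La;N)>0\iff\text{$\La+N$ is even and contains $N$ primitively.}
\end{equation}
Over $\ZZ$, the same statements hold for $\alpha(\La;N)=\prod_p\alpha_p(\La;N)$.

\begin{defi}
Let $M$ be a non-degenerate even lattice, and let $\phi$ be a real function on its overlattices. Write $\phi(N)=\sum_{M\subseteq M'\subseteq N}u(M')$. For an even lattice $\La\supseteq M$ of rank $n$ put
\begin{equation}\label{A}
A_\phi(\La)=\sum_{M'}\phi(M')\,\alpha(\La;M')=\sum_{M'}u(M')\,[\La+M':\La]^{\,n+1-2k}\,\alpha(\La+M').
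\end{equation}
Over $\ZZ_p$ we use the same notation, with $\alpha_p$ in place of $\alpha$.
\end{defi}

\subsection{Poincar\'e series}
Let $0\le n\le g$ and $w\in\HH_n$. Let $\Delta_n$ be the kernel of the projection of the Klingen parabolic subgroup of $\Sp_{2g}(\ZZ)$ onto $\Sp_{2n}(\ZZ)$. Consider
\[
K_w(Z)=\sum_{\gamma\in\Delta_n\backslash\Sp_{2g}(\ZZ)}\det(CZ+D)^{-k},\qquad
(C\ D)=\begin{pmatrix}1_n&0&w&0\\0&0&0&1_{g-n}\end{pmatrix}\gamma .
\]
We use the following facts from \cite[\S\S5--7]{Kl}. The series converges absolutely and locally uniformly. For $n=g$ it is a cusp form. For $n<g$ the Siegel operator maps it to the series $K_w$ of genus $g-1$. The $K_w$, for all $n$ and $w$, span $\MM\otimes\mathbb C$.

\begin{lemma}\label{exp}
For $T>0$ of size $g$ we have
\[
a_T(K_w)=\sum\det(C)^{-k}e(TW),\qquad W=C^{-1}D,
\]
where the sum runs over the terms with $\det C\ne0$, modulo integral translations. Moreover:
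\begin{enumerate}
\item The condition $\det C\neq0$ does not depend on $w$. We have $\im W\ge0$. If $v$ is a rational row vector with $v(\im W)v^t=0$, then $vW$ is rational.
\item For every real $T>0$,
\[
\sum|\det C|^{-k}|e(TW)|\ll_{T,k}\sup_{\im Z=1_g}\sum_\gamma|\det(CZ+D)|^{-k}<\infty .
\]
\end{enumerate}
In particular, the functionals $a_T$ form a bounded set.
\end{lemma}

\begin{proof}
We have $CD^t=DC^t$ and $D\bar C^t-C\bar D^t=2i\diag(\im w,0)$, and the last $g-n$ rows of $(C\ D)$ are integral. If $uC=0$, the second identity shows that the first $n$ entries of $u$ vanish. So $C$ is singular exactly when its last $g-n$ rows are dependent. In that case we may take $u\neq0$ rational. Then $v=uD\ne0$ is rational and $Cv^t=0$. The corresponding term is invariant under $Z\mapsto Z+\tau v^tv$ for $\tau\in\RR$, so the sum of its translates has no Fourier coefficient of index $T>0$.

If $C$ is invertible, the term is $\det(C)^{-k}\det(Z+W)^{-k}$ with $\im W=C^{-1}\diag(\im w,0)\bar C^{-t}$. Unfolding and \eqref{siegel} give the formula and (ii). If $v(\im W)v^t=0$, then the first $n$ entries of $u=vC^{-1}$ vanish. Hence $u$ is rational, and so is $vW=uD$. Finally, Minkowski reduced half-integral matrices satisfy $T\ge c1_g$ for a constant $c>0$, so (ii) gives boundedness.
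\end{proof}

\subsection{Fourier--Jacobi coefficients}
Let $M$ be even and positive definite of rank $r$, and let $\La=M\oplus\ZZ y_1\oplus\dots\oplus\ZZ y_s$ be even and positive semi-definite. Let $\mu\in(M^\vee)^s$ be the orthogonal projection of $y$ to $M_\QQ$, and let $B=q(y-\mu)$ be the moment matrix of $y-\mu$. We write $\La=\La(\mu,B)$. Note that $\det\La=\det M\det B$.

We call a function $d$ on these lattices a \emph{Jacobi function of index $M$} if the series
\[
h_\mu(\tau)=\sum_Bd(\La(\mu,B))\,e(B\tau),\qquad\mu\in(M^\vee/M)^s,
\]
form a holomorphic modular form of genus $s$ and weight $\kappa=k-r/2$ for the dual Weil representation of $M$. By the theta decomposition \cite{Zi}, the function $\La\mapsto c_\La(F)$ is a Jacobi function. So is $\La\mapsto c_{\La+M'}(F)$ for any overlattice $M'$ of $M$, since a Jacobi form of index $M'$ is also one of index $M$.

\begin{lemma}\label{abel}
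Let $d$ be a Jacobi function, let $s\ge1$, and let $\chi$ be a periodic function of $B$. There are constants $\theta$ and $c>0$ such that, as $t\to0^+$,
\[
t^{s(\kappa+1)}\sum_{B>0}\chi(B)\det(B)\,d(\La(\mu,B))\,e^{-2\pi t\tr B}=\theta+O(e^{-c/t}).
\]
If $d(\La(\mu',0))=0$ for all $\mu'$, then $\theta=0$.
\end{lemma}

\begin{proof}
We may assume that $\chi(B)=e(RB)$ with $R$ rational. By modularity,
\[
h_\mu(R+\tau)=\det(\tau/i)^{-\kappa}\big(\theta'+O(e^{-c/t})\big)\qquad\text{for }\|\tau-it1_s\|\le t/2,
\]
where $\theta'$ is a linear combination of the constant terms of the $h_{\mu'}$. Apply the operator $\det(\partial/\partial\tau)$, which multiplies $e(B\tau)$ by a constant times $\det B$, and evaluate at $it1_s$. The main term becomes homogeneous of degree $-s(\kappa+1)$ in $t$. The error stays exponentially small by Cauchy's estimates.
\end{proof}

For a bounded function $f$ of $B$, and $r+s=g$, consider the mean
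\[
\mathfrak m(f)=\lim_{t\to0^+}t^{s(\kappa+1)}\sum_{B>0}f(B)\det(B)^{\rho_g+1}e^{-2\pi t\tr B}.
\]
These are Riemann sums in the variable $tB$. Hence $\mathfrak m(f)$ is a fixed positive multiple of the average of $f$ when $f$ is periodic. Also $\mathfrak m(f)=0$ if $f(B)\to0$ as $B\to\infty$. Here and below, $B\to\infty$ means that the least eigenvalue of $B$ diverges.

\section{The accumulation rays of the modular cone}\label{sec3}

Define primitive coefficients $c^*_N$, for positive definite $N$, by $c_N=\sum_{N'\supseteq N}c^*_{N'}$. If $N$ has rank $r$, then $c_N^*(E)=\varpi_r\det(N)^{\rho_r}\alpha(N;N)\ne0$. For $F\in\MM$ we may therefore put
\[
\phi_F(N)=c^*_N(F)/c^*_N(E).
\]
The next result determines all limits of the functionals $a_T$. In genus $2$ it follows from the work of B\"ocherer and Das \cite{BD}, on which \cite{Z1} relies. For $M=0$, estimates of this type are due to Kitaoka \cite{Ki}.

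\begin{prop}\label{asym}
\begin{enumerate}
\item Every sequence of pairwise non-isometric positive definite even lattices of rank $g$ has a subsequence of the form $\La(\mu,B_j)$, where $M$ and $\mu$ are fixed, $0\le\rk M<g$ and $B_j\to\infty$.
\item Fix such $M$ and $\mu$, and let $F\in\MM$. For $\La=\La(\mu,B)$ we have
\[
a_\La(F)=A_{\phi_F}(\La)+o(1)\qquad\text{as }B\to\infty.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose reduced matrices. On a subsequence, the first $r<g$ diagonal entries are bounded and the others diverge. The first $r$ rows are then bounded, so we may take them constant. A reduced matrix is comparable to its diagonal, whence $B_j\to\infty$.

(ii) Let $u$ correspond to $\phi_F$ as in \eqref{A}, and consider the Jacobi function
\[
d(\La)=c_\La(F)-\sum_{M'}u(M')\,c_{\La+M'}(E).
\]
The quotient of $\La(\mu',0)$ by its radical is an overlattice $N$ of $M$, and
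\[
\sum_{M'}u(M')c_{N+M'}(E)=\sum_{N'\supseteq N}\phi_F(N')c^*_{N'}(E)=c_N(F).
\]
So $d(\La(\mu',0))=0$ for all $\mu'$. The bounded function $f(B)=a_\La(F)-A_{\phi_F}(\La)$ is a constant multiple of $d(\La)/\det(B)^{\rho_g}$. Lemma~\ref{abel} gives $\mathfrak m(\chi f)=0$ for all periodic $\chi$.

Now expand $a_\La(F)$ by Lemma~\ref{exp}. Let $T$ be the matrix of $\La$, and let $W'$ be the lower right $s\times s$ block of $W$. For $B\ge1_s$ we have $T\ge c1_g$ and $\tr(T\im W)\ge\tr(B\im W')$. By dominated convergence, the terms with $\im W'\ne0$ contribute $o(1)$. In the other terms $W'$ is rational. Expanding the Siegel series as well, we find
\[
f(B)=\sum_Rf_R\,e(RB)+o(1),\qquad\sum_R|f_R|<\infty,
\]
where $R$ runs over representatives of $\Sym_s(\QQ/\ZZ)$. Taking $\chi(B)=e(-RB)$ gives $f_R=0$.
\end{proof}

\section{Zeros of non-negative combinations of Siegel series}\label{sec4}

In this section all lattices are over $\ZZ_p$, and $k$ may be any integer greater than $g+1$. We fix $M$ and $\phi$, write $A=A_\phi$, and put $A(\La)=0$ if $\La$ is not even. Note that $A(\La)$ is the density of the image, under the moment map, of the measure $\varphi(x)\,dx$, where
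\[
\varphi(x)=\sum_{M':\,x(M')\subset H}u(M').
\]
The function $\varphi$ is locally constant and depends only on $x|_M$. If $x|_M$ preserves $q$, then $\varphi(x)=\phi(x^{-1}(H)\cap M_\QQ)$.

\begin{thm}\label{local}
Let $g\le6$, and suppose that $A\ge0$ on all even lattices of rank $g$ containing $M$. If $A$ vanishes at such a lattice $(\La,q_0)$, then it vanishes at $(\La,q)$ for all $q$ close to $q_0$ with $q|_M=q_0|_M$.
\end{thm}

We need three lemmas. The first is a recursion on the rank, in the spirit of those of Katsurada \cite{Ka}. For $a>1$ put $m_a(z)=|z|^{-a}$ if $|z|>1$, and $m_a(z)=(1-1/p)^{-1}$ if $|z|=1$. Define
\[
J_a(t)=\int_{|z|\ge1}m_a(z)\psi(zt)\,dz .
\]
For $t\in\ZZ_p$, a direct computation gives
\begin{equation}\label{J}
J_a(t)=(1-p^{-a})\sum_{i\ge0,\ p^i\mid t}p^{i(1-a)}>0 .
\end{equation}

\begin{lemma}\label{rec}
Let $\La=\La_1\oplus\ZZ_py$ be even of rank $n\le g$, with $M\subseteq\La_1$. The sum need not be orthogonal. For $h\in\La_{1,\QQ}$ put $\La_h=\La_1+\ZZ_ph$ and $f(h)=[\La_h:\La_1]^{n-2k}A(\La_h)$. Then $f$ is integrable and $\La_1$-periodic, and
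\[
A(\La)=\int_{\La_{1,\QQ}}f(h)\,J_{k-n+1}\big(q(y+h)\big)\,dh,\qquad\operatorname{vol}(\La_1)=1.
\]
\end{lemma}

\begin{proof}
By \eqref{A} it suffices to prove the formula with $\alpha_p$ in place of $A$, for any lattice $\La$ with $q(y)\in\ZZ_p$, and to apply it to each $\La+M'$.

Let $z$ be the last diagonal entry of $R$. The integrand defining $\alpha_p(\La)$ is $\ZZ_p$-periodic in $z$. So we may restrict to $|z|\ge1$, giving the weight $(1-1/p)^{-1}$ to $|z|=1$. Write
\[
R=\begin{pmatrix}R_1+zhh^t&zh\\zh^t&z\end{pmatrix},\qquad dR=|z|^{n-1}dR_1\,dh\,dz .
\]
Then $\tr RT=\tr R_1T_1+zq(y+h)$, where $T_1$ is the matrix of $\La_1$.

Let $i=[\La_h:\La_1]$, and let $\nu_h(R_1)$ be computed in a basis of $\La_h$. For $v=(v_1,v_2)$ put $t=z(v_2+h^tv_1)$. The vectors $v$ and $Rv$ are both integral if and only if
\[
v_1\in\La_h^*,\qquad t\in\ZZ_p,\qquad R_1v_1+th\in\La_1 .
\]
This set has volume $|z|^{-1}i^{-2}\nu_h(R_1)^{-1}$. Hence $\nu(R)=|z|\,i^2\nu_h(R_1)$. The integral of $\nu_h(R_1)^{-k}\psi(\tr R_1T_1)$ over $R_1$ is $i^n\alpha_p(\La_h)$, and the formula follows.
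\end{proof}

\begin{lemma}\label{lower}
Suppose that $A\ge0$ in rank $g$, and let $\La_1\supseteq M$ be even of rank less than $g$. Then $A(\La_1)\ge0$. If $A(\La_1)=0$, then $\varphi(x)=0$ for every $x\colon\La_1\to H$ preserving $q$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $A(\La_1)$ is the average of $A(\La_1\oplus\ZZ_py,q)$ over all even extensions $q$ of the form of $\La_1$. This gives $A\ge0$, by descending induction on the rank.

If $A(\La_1)=0$, then by continuity $A$ vanishes at every extension, in particular at the one with $y$ in the radical. There $q(y+h)=q(h)$, which is integral on the support of $f$. Lemma~\ref{rec} and \eqref{J} give $f=0$. Iterating, $A$ vanishes on all overlattices of $\La_1$.

Let $M'$ be such that $\La_1+M'$ is even and contains $M'$ primitively. By \eqref{pos}, the equation $A(\La_1+M')=0$ expresses $\phi(M')$ in terms of the values of $\phi$ at larger lattices with the same property. By descending induction, $\phi(M')=0$. This applies to $M'=x^{-1}(H)\cap M_\QQ$.
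\end{proof}

Let $V$ be a non-degenerate quadratic space over $\QQ_p$, and let $\gamma_V(z)$ be the Weil index of the form $zq$. By \cite{We}, every Schwartz function $\bar f$ on $V$ satisfies
\begin{equation}\label{weil}
\int_V\bar f(v)\psi(zq(v))\,dv=c\,\bar f(0)\,|z|^{-\dim V/2}\gamma_V(z)\qquad\text{for $|z|$ large},
\end{equation}
with $c>0$. If $\dim V$ is even, then $\gamma_V(z)=\chi_V(z)\gamma_V(1)$, where $\chi_V$ is the discriminant character. If moreover $\chi_V=1$, then $\gamma_V=1$ when $V$ is split, and $\gamma_V=-1$ when its anisotropic kernel has dimension $4$.

\begin{lemma}\label{sign}
Let $\lambda\ge3$. If the anisotropic kernel of $V$ has dimension at most $3$, then the real function
\[
\eta_V(t)=\int_{\QQ_p}|z|^{-\lambda}\gamma_V(z)\big(\psi(zt)-1\big)\,dz
\]
takes negative values arbitrarily close to $t=0$.
\end{lemma}

\begin{proof}
Since $\eta_V(p^2t)=p^{2-2\lambda}\eta_V(t)$, one negative value suffices.

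Let $\dim V$ be even. If $\chi_V=1$, then $V$ is split and $\eta_V(1)<0$. If $\chi_V\ne1$, then $\eta_V(t)=\chi_V(t)|t|^{\lambda-1}\eta_V(1)$. This is not identically zero by Fourier inversion, so it takes both signs.

Let $\dim V$ be odd, and choose $d$ such that $V\perp\langle d\rangle$ has trivial discriminant character. Then $\gamma_V(z)=\pm\gamma_{\langle-1\rangle}(dz)$ with a constant sign. So it is enough to show that $\eta_{\langle-1\rangle}$ takes both signs. Let $v_i(t)$ be the volume of $\{v\in\ZZ_p:v^2\equiv t\bmod p^i\}$. By \eqref{weil} and \eqref{J},
\[
\eta_{\langle-1\rangle}(t)=c'\sum_{i\ge1}p^{i(3/2-\lambda)}\big(v_i(t)-v_i(0)\big),\qquad c'>0 .
\]
This holds for small $t$, hence by homogeneity for all $t\in\ZZ_p$. For $t=p$ the first term is zero and all others are negative. For $t=1$ the first non-zero difference $v_i(1)-v_i(0)$ is $\delta=1/p$ at $i=1$ if $p$ is odd, and $\delta=1/4$ at $i=3$ if $p=2$. All later differences are at least $-\delta$. As $p^{3/2-\lambda}<1/2$, the sum is positive.
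\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
We claim that $\varphi(x)=0$ for every \emph{non-injective} $x\colon\La\to H$ with $q\circ x=q_0$. Granting this, compactness shows that the moment map is a submersion on the part of the support of $\varphi$ lying over some neighborhood of $q_0$. The density $A$ is then locally constant near $q_0$, which proves the theorem.

Let $v_0\neq0$ lie in the kernel of $x$. It lies in the radical of $\La_\QQ$, hence not in $M_\QQ$. So we can write $\La=\La_1\oplus\ZZ_py$ with $M\subseteq\La_1$ and, after scaling, $v_0=y+h_0$ with $h_0\in\La_{1,\QQ}$. Then $x(\La_{h_0})\subset H$. The function $f$ of Lemma~\ref{rec} is non-negative, and by Lemma~\ref{lower} it suffices to show that $f(h_0)=0$. Write $\La_{1,\QQ}=V_0\perp V$, where $V_0$ is the radical. Then $\dim V\le5$.

\textbf{First case: $V$ is anisotropic.} The vectors of integral norm in an anisotropic $p$-adic space form a group, so the same holds in $\La_\QQ$. If $f(h)\ne0$, then $q_0(h)\in\ZZ_p$, and hence $q_0(y+h)\in\ZZ_p$. Lemma~\ref{rec} and \eqref{J} give $f=0$.

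\textbf{Second case: $V$ is isotropic.} Since $\dim V\le5$, its anisotropic kernel has dimension at most $3$. Let $q_t$ be obtained from $q_0$ by adding $t$ to the last diagonal entry. Put
\[
\bar f(v)=\int_{V_0}f(h_0+h+v)\,dh,\qquad v\in V.
\]
This function is locally constant. It has compact support, because $f(h)\ne0$ forces $(h,\La_1)\subset\ZZ_p$. By Lemma~\ref{rec},
\[
A(\La,q_t)-A(\La,q_0)=\int_{|z|\ge1}m_{k-g+1}(z)\big(\psi(zt)-1\big)\int_V\bar f(v)\psi(zq_0(v))\,dv\,dz .
\]
Only $|z|>|t|^{-1}$ contributes. For small $t$, \eqref{weil} therefore gives
\[
0\le A(\La,q_t)=c\,\bar f(0)\,\eta_V(t),\qquad\lambda=k-g+1+\tfrac12\dim V .
\]
By Lemma~\ref{sign} we get $\bar f(0)=0$, and so $f(h_0)=0$.
\end{proof}

\section{The modular cone is polyhedral in genus at most 6}\label{sec5}

\begin{lemma}\label{gap}
Let $\mathcal G$ be a bounded subset of a finite-dimensional real vector space. Suppose that for every linear form $F\ge0$ on $\mathcal G$, the non-zero values of $F$ on $\mathcal G$ are bounded away from $0$. Then the cone spanned by $\mathcal G$ is spanned by a finite subset of $\mathcal G$.
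\end{lemma}

\begin{proof}
We may assume that $\mathcal G$ spans the space, and argue by induction on the dimension. To each $F\neq0$ we attach a finite set $\mathcal G_F\subseteq\mathcal G$ such that every $F'$ near $F$ which is non-negative on $\mathcal G_F$ is non-negative on $\mathcal G$.

If $F(v)<0$ for some $v\in\mathcal G$, take $\mathcal G_F=\{v\}$. Otherwise $\mathcal G\cap\ker F$ inherits the hypothesis. Indeed, if $F'\ge0$ on this set, then $F'+tF\ge0$ on $\mathcal G$ for $t$ large. Let $\mathcal G_F$ be a finite subset of $\mathcal G\cap\ker F$ spanning the same cone. It has the required property, since every $F'$ near $F$ is positive on $\mathcal G\setminus\ker F$.

By compactness of the unit sphere, a finite union of sets $\mathcal G_F$ has the same dual cone as $\mathcal G$. We conclude by Farkas' lemma.
\end{proof}

If $\mathcal G$ consists of positive multiples of rational vectors, the conclusion also holds for the cone that these vectors generate over $\QQ_{\ge0}$.

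\begin{proof}[Proof of Theorem~\ref{modular} (i)]
The $a_T$ form a bounded set, and the $a_T(E)$ lie between two positive constants. By Lemma~\ref{gap} it suffices to exclude the following situation: $a_\La(F)\ge0$ for all $\La$ of rank $g$, and $0<a_{\La_j}(F)\to0$ along a sequence.

By Proposition~\ref{asym} we may assume that $\La_j=\La(\mu,B_j)$ with $B_j\to\infty$. Let $S$ be the set of primes dividing $|M^\vee/M|$. We may also assume that the form of $\La_j$ converges over $\ZZ_p$ to some $q_p$, for each $p\in S$. For tuples of even $\ZZ_p$-lattices $\La_p\supseteq M\otimes\ZZ_p$ of rank $g$, put
\[
A_S\big((\La_p)_{p\in S}\big)=\sum_{M'}\phi_F(M')\prod_{p\in S}\alpha_p(\La_p;M').
\]
For a global lattice $A_{\phi_F}=A_S\prod_{p\notin S}\alpha_p$. Hence $A_S$ vanishes at $(q_p)_p$ by Proposition~\ref{asym}.

Next, $A_S\ge0$ everywhere. Given a tuple, let $M_1$ be the overlattice of $M$ whose localizations are the saturations of $M$ in the $\La_p$. We may approximate the tuple by global lattices containing $M_1$ primitively, and let $B\to\infty$ within a congruence class. Proposition~\ref{asym} for $M_1$ then gives the inequality.

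We claim that $A_S$ vanishes near $(q_p)_p$. Choose an open neighborhood $\mathcal U_p$ of $q_p$, among the forms with the given restriction to $M$, on which the span of the vectors $(\alpha_p(\cdot\,;M'))_{M'}$ has minimal dimension. A linear combination of the functions $\alpha_p(\cdot\,;M')$ which vanishes near $q_p$ then vanishes on $\mathcal U_p$. Applying Theorem~\ref{local} to one prime at a time, with the other components fixed, we find that $A_S=0$ on $\prod_p\mathcal U_p$.

So there is a congruence class of matrices $B$, containing $B_j$ for all large $j$, on which $A_{\phi_F}(\La(\mu,B))=0$. Let $\chi$ be its characteristic function. By Proposition~\ref{asym}, the function $\chi(B)a_{\La(\mu,B)}(F)$ has mean zero. Lemma~\ref{abel} then holds with $\theta=0$, and shows that
\[
\sum_{B>0}\chi(B)\det(B)^{\rho_g+1}a_{\La(\mu,B)}(F)\,e^{-2\pi t\tr B}\longrightarrow0\qquad\text{as }t\to0^+ .
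\]
All terms are non-negative, so they all vanish. This contradicts $a_{\La_j}(F)>0$.
\end{proof}

\section{Non-polyhedral modular cones}\label{sec6}

We first choose $M$ and $\phi$ such that $A_\phi$ is positive with infimum zero. We then construct a modular form whose coefficients are \emph{exactly} $A_\phi(\La)$ on the lattices containing $M$ primitively, and are positive elsewhere.

In this section $k\to\infty$, and constants do not depend on $k$ unless indicated. A quantity is \emph{moderate} if it is bounded by the $k$-th power of a constant. It is \emph{negligible} if it is $k^{-k/2}$ times a moderate one.

\subsection{The lattice $M$}
Let $s=1$ if $g\ge7$ is odd, and $s=2$ if $g\ge10$ is even. Put $r=g-s$ and $m=r/2-s-2\ge0$. We use a positive definite even lattice $M$ of rank $r$ such that the odd part of $|M^\vee/M|$ is squarefree and
\begin{equation}\label{M}
M\otimes\ZZ_2\cong U(2)^s\perp U^m\perp D_4 .
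\end{equation}
Such lattices exist. Indeed, the form $Q_\ell=x^2+xy+\frac{\ell+1}4y^2$ is isometric to $U$ over $\ZZ_2$ for every prime $\ell\equiv7\bmod8$, and we may use distinct primes for the $s+m$ planes. For $g=7$ one can take $M=Q_7(2)\perp D_4$.

We say that $M$ is \emph{$n$-rigid} if, in any positive definite even lattice of rank at most $n$, all sublattices isometric to $M$ span the same subspace. Every $M$ is $r$-rigid.

\begin{lemma}\label{rigid}
If $g$ is even and sufficiently large, then $M$ can be chosen $g$-rigid.
\end{lemma}

\begin{proof}
Adding copies of $E_8$ to four fixed lattices, we obtain in every even rank $r\ge8$ a genus as above, with bounded determinant and with level dividing a fixed integer $l$. We argue as in the theorem of Conway and Thompson. By Siegel's formula, the average over the genus of the number of $v\in M^\vee$ with $0<q(v)\le l$ is $O\big((2\pi l)^{r/2}/\Gamma(r/2)\big)$. For large $r$, some $M$ in the genus has no such vector.

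Suppose that a lattice of rank at most $r+2$ contains $M$ and a copy $M_1\not\subset M_\QQ$ of it. The projection of $M_1$ to $M^\perp$ has rank $1$ or $2$, and its norms lie in $l^{-1}\ZZ$. By Hermite's bound, its dual contains $v\ne0$ with $q(v)\le l/3$. The projection of $v$ to $M_{1,\QQ}$ is a non-zero vector of $M_1^\vee$ of norm at most $l/3$, a contradiction.
\end{proof}

For even $g$ we fix such an $M$. Thus $M$ is $(g-1)$-rigid in all cases.

Over $\ZZ_2$ we have $D_4\cong Q_3\perp Q_3(2)$. So the $2$-part $\mathcal D$ of $M^\vee/M$ is a non-degenerate quadratic space over $\mathbb F_2$ of dimension $2s+2$ and Witt index $s$. Its isometries lift to $M\otimes\ZZ_2$ by Hensel's lemma. The overlattices $M_I$ of $M$ correspond to the totally singular subspaces $I\subset\mathcal D$. Fix a basis $\mu^0$ of such a subspace of dimension $s$.

\begin{prop}\label{example}
For large $k$ there is a function $\phi(M_I)$, depending only on $\dim I$, with the following properties.
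\begin{enumerate}
\item $\phi(M)$ is bounded. For $I\ne0$, the value $\phi(M_I)$ is moderate and at least $1$.
\item $A_\phi(\La)>0$ for every positive definite $\La=\La(\mu,B)$ of rank $g$.
\item $A_\phi(\La(\mu^0,B))\to0$ as $B\to0$ in the $2$-adic topology.
\item If $s=1$, then $A_\phi(\La(\mu^0,B))=O_k(|B|_2^{\kappa-1})$, and $A_\phi(\La(\mu,B))$ depends only on the isometry class of $\La(\mu,B)$.
\end{enumerate}
\end{prop}

\begin{proof}
Only the prime $2$ matters, so we work over $\ZZ_2$. Put $\beta_I=\alpha_2(\La;M_I)/\alpha_2(M;M_I)$. It vanishes unless $I\perp\mu$, and in that case
\begin{equation}\label{beta}
\beta_I=2^{s\dim I}\sum_{R\in\Sym_s(\QQ_2/\ZZ_2)}\nu(R)^{r-k}\,G_I(R)\,\psi(\tr RB),
\end{equation}
where $G_I(R)$ is the average of $\psi(\tr Rq(\mu+h))$ over $h\in M_I^s$.

To see this, note that by Witt's theorem \cite[\S4]{Kn} every primitive embedding of $M_I$ in $H$ is equivalent to the standard one in $(M_I\oplus M_I^*)\perp U^{k-r}$. Write $x(y)=(-h,\xi,v)$ accordingly. Prescribing the inner products with $M$ determines $\xi$, and contributes the factor $[M^*:M_I^*]^s$. The remaining condition is $q(v)=q(y+h)=B+q(\mu+h)$. This proves \eqref{beta}. In particular $\beta_I=2^{s\dim I}+o(1)$ uniformly, whenever $I\perp\mu$.

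Put $\phi(M_I)=1/\alpha_2(M;M_I)\sim2^{2k-r-1}$ if $\dim I=1$, and $\phi(M_I)=1$ if $\dim I=2$. Let
\[
\Sigma(\mu,B)=\sum_{I\ne0}\phi(M_I)\alpha_2(\La;M_I)=\sum_{\dim I=1}\beta_I+\epsilon_k\sum_{\dim I=2}\beta_I,
\]
where $\epsilon_k\to0$ is the common value of $\alpha_2(M;M_I)$ for $\dim I=2$. Finally put $\phi(M)=-\Sigma(\mu^0,0)/\alpha_2(M;M)$. Since $\Sigma(\mu^0,0)=2^s(2^s-1)+o(1)$, part (i) holds.

A quadratic form over $\mathbb F_2$ in at least $s+2$ variables has at least $2^s$ zeros. Equality holds only for the sum of an anisotropic plane and the zero form in $s$ variables. So, unless $\mu$ is a basis of a totally singular subspace, $\mu^\perp$ contains at least $2^s$ singular lines. In that case $A_\phi\ge2^s-o(1)$.

In the remaining case we may assume that $\mu=\mu^0=(\mathbf e_1,\dots,\mathbf e_s)$, where $\mathbf e_i,\mathbf f_i$ are hyperbolic pairs and $2\mathbf e_i,\mathbf f_i$ is a basis of $U(2)^s$. Only subspaces $I\subseteq\langle\mu\rangle$ contribute. Let $\Xi$ be the $s\times s$ matrix whose columns are the $\mathbf e$-coordinates of the vectors $\mu_j+h_j$. Averaging first over the $\mathbf f$-coordinates, we obtain
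\[
G_I(R)=\operatorname{Prob}(\Xi R\text{ is integral})\cdot\nu(R)^{-m}\cdot G(R),
\]
where $G$ is the normalized Gauss sum of $D_4$. It satisfies $|G(R)|=\nu(R)^{-1}\nu(2R)^{-1}$. Call $R\neq0$ \emph{cyclic} if $R\equiv zvv^t$ with $v$ primitive. If $|z|=2^j$, then
\[
G(R)=(-2)^{-j}(-2)^{1-j}=-2\,\nu(R)^{-2}.
\]

For $I=0$ the matrix $\Xi$ is invertible over $\ZZ_2$, so $\beta_0=1$. Hence $A_\phi=\Sigma(\mu^0,B)-\Sigma(\mu^0,0)$, which gives (iii). For a line $I$ the reduction of $\Xi$ has corank at most $1$, so only $R=0$ and cyclic $R$ contribute. For cyclic $R$ the probability is $2^{s-1}\nu(R)^{-s}$ if $v$ spans $I$, and zero otherwise. Since $k-r+s+m+2=\kappa$, the lines contribute to $A_\phi$ the quantity
\begin{equation}\label{lines}
4^s\sum_{R\text{ cyclic}}\nu(R)^{-\kappa}\big(1-\re\psi(\tr RB)\big).
\end{equation}
For $s=1$ this proves (ii) and the bound in (iv).

Let $s=2$, and write $B=2^{j-1}B_0$ with $B_0$ primitive. Taking $R=2^{-j}vv^t$ with $v^tB_0v$ odd, we see that \eqref{lines} is $\gg2^{j(2-\kappa)}$. For the plane $I=\langle\mu\rangle$, the coefficients in \eqref{beta} are $O(\nu(R)^{-\kappa})$. We have $\psi(\tr RB)=1$ unless $\nu(R)\ge2^j$, and there are $O(4^i)$ classes with $\nu(R)=2^i$. So the plane contributes $O(\epsilon_k2^{j(2-\kappa)})$, and (ii) follows.

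Finally let $s=1$. The value $A_\phi$ depends only on $B=\det\La/\det M$ and on whether $\mu\in\mathcal D$ is zero, singular and non-zero, or non-singular. The vector $\mu$ is non-singular exactly when $B\notin\ZZ_2$. The radical of the bilinear form on $\La/2\La$ has dimension $5$ if $\mu=0$, and $3$ otherwise. This completes (iv).
\end{proof}

\subsection{An approximate solution}
Since $\phi$ depends only on the determinant, it is defined on every lattice isometric to an overlattice of $M$.

\begin{lemma}\label{approx}
There is $F\in\MM$ such that, for all positive definite even $\La$ of rank at most $g$,
\begin{equation}\label{F0}
a_\La(F)=\alpha(\La)+\sum_N\big(\phi(N)-1\big)\alpha(\La;N)+(\text{uniformly negligible}),
\end{equation}
where $N\subset\La_\QQ$ runs over the lattices isometric to an overlattice of $M$. The right-hand side is uniformly moderate. It is at least $1-o(1)$ if $\La$ contains no primitive copy of $M$.
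\end{lemma}

\begin{proof}
Let $P$ be an overlattice of $M$. Restrict the Eisenstein series of genus $g+r$ to $\HH_g\times\HH_r$, and let $F_P\in\MM$ be its coefficient of index $P$ in the second variable. Then $c_\La(F_P)=\sum c_{\La^+}(E)$. The sum runs over the even positive semi-definite forms on $\La\oplus P$ extending the given ones, and $\La^+=\La+P$ is the quotient by the radical. Let $\La$ have rank $n$ and $\La^+$ rank $n+j$.

We show that the terms with $j\ge1$ are negligible. Put $P_0=P\cap\La_\QQ$, $\delta=|P_0^\vee/P_0|$ and $i=[\La+P_0:\La]$. Then $\det\La^+\ll\det\La/(i^2\delta)$. So one term contributes to $a_\La(F_P)$ at most a moderate multiple of
\[
|\varpi_{n+j}/\varpi_n|\,\det(\La)^{-j/2}\,(i^2\delta)^{-\rho_{n+j}}.
\]
Given $i$ and $\delta$, the number of choices for $P_0$, for $\La+P_0$, and for the embedding of the former in the latter, is at most polynomial in $i\delta$. The form is then determined by the projections to $\La^\vee$ of $j$ vectors from a fixed basis of $P$. Using a reduced basis of $\La$, one sees that each projection has $O(\det(\La)^{1/2})$ possible values. The sum over $i$ and $\delta$ is bounded for large $k$, and $\varpi_{n+j}/\varpi_n$ is negligible by Stirling's formula.

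The terms with $j=0$ correspond to isometric embeddings $\iota\colon M_\QQ\to\La_\QQ$, and each contributes $[\La+\iota P:\La]^{n+1-2k}\alpha(\La+\iota P)$. By \eqref{mob}, M\"obius inversion in $P$ gives forms $F_P^*$ with $a_\La(F^*_P)=\sum_\iota\alpha(\La;\iota P)$, up to a negligible error. Now take
\[
F=E+\sum_P\frac{\phi(P)-1}{|\mathrm O(P)|}\,F^*_P,
\]
where $P$ runs over the isometry classes of overlattices of $M$.

The number of $N$ with $\La+N$ even and $[\La+N:\La]=i$ is at most polynomial in $i$, and for these $\alpha(\La;N)\ll i^{n+1-2k}$. So \eqref{F0} is moderate. Negative terms arise only from $N\cong M$. If $\La$ contains no primitive copy of $M$, they have $i\ge2$ by \eqref{pos}, and their sum is $o(1)$.
\end{proof}

\subsection{Correction of the error}
The next lemma uses the asymptotic orthogonality of Poincar\'e series of large weight; compare \cite{KST}. Fix $r\le n\le g$ and a finite set $\mathcal N$ of positive definite even lattices of rank $r$. In this subsection $r$ is arbitrary. Let $\mathcal L$ be the set of isometry classes of positive definite even lattices of rank $n$ containing some $N\in\mathcal N$ primitively.

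Let $\mathcal J$ be the space of functions $\varepsilon\colon\mathcal L\to\RR$ such that $\varepsilon(\La)\det(\La)^{\rho_n}$, extended by zero to degenerate lattices, is a Jacobi function of index $N$ for every $N\in\mathcal N$. It has finite dimension, and its elements are bounded by Hecke's estimate. We give it the supremum norm.

\begin{lemma}\label{correct}
For large $k$ and every $\varepsilon\in\mathcal J$ with $\|\varepsilon\|\le1$, there is $G\in\MM$ such that $a_\La(G)$ is
\begin{enumerate}
\item zero if $\rk\La<n$, and equal to $\varepsilon(\La)$ if $\La\in\mathcal L$;
\item negligible for the other $\La$ of rank $n$, and moderate for all $\La$, uniformly in $\La$ and $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=n-r$ and $Y=\diag(k1_r,1_t)$. Let $\Omega$ be a set of points $w\in\HH_n$ with bounded real part and $\im w\ge cY$, for a constant $c>0$.

\textbf{First step: bounds for $K_w$ on $\Omega$.} Differentiating $\log\det$ shows that $|\det w|$ increases with $\im w$. It also shows that $|\det(z+w)|$ changes by a bounded factor, uniformly in $z\in\HH_n$, along the segment from $\re w+icY$ to $iY$. Hence
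\[
|\det(z+w)|\gg|\det(z+iY)|\ge|\det(z+i1_n)|\qquad\text{for }w\in\Omega .
\]
The same inequalities follow for the terms $\det(CZ+D)$ attached to $w$, $iY$ and $i1_n$. Letting $Z\to i\infty$, they follow for $\det C$. At $w=i1_n$ this determinant is a Gaussian integer, so $|\det C|\gg1$ on $\Omega$ whenever it is non-zero. Lemma~\ref{exp} in the fixed weight $k_0=2g+2$ gives
\begin{equation}\label{k0}
\sum|\det C|^{-k_0}|e(TW)|\ll1,
\end{equation}
uniformly in $w\in\Omega$ and in half-integral $T>0$. This holds in each genus from $n$ to $g$. Thus $a_\La(K_w)$ is uniformly moderate. It vanishes if $\rk\La<n$.

For $T$ of size $n$, Lemma~\ref{exp} says that $a_T(K_w)$ is the Poincar\'e series
\[
\mathcal P_T(w)=\sum_\gamma\det(C_\gamma w+D_\gamma)^{-k}e(T\,\gamma w),
\]
summed over $\Sp_{2n}(\ZZ)$ modulo translations on the left. Let $\mathcal P'_T$ be the part where the first $r$ columns of $C_\gamma$ vanish. For the other terms, the Cauchy--Binet formula gives
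\[
|\det(iC_\gamma Y+D_\gamma)|^2=\det Y\cdot\det(C_\gamma YC_\gamma^t+D_\gamma Y^{-1}D_\gamma^t)\ge k .
\]
By \eqref{k0}, the difference $\mathcal P_T-\mathcal P'_T$ is uniformly negligible on $\Omega$.

\textbf{Second step: an approximate lift.} Fix $N\in\mathcal N$, identified with its matrix. Let $(h_\mu)$ be the cusp form of genus $t$ with coefficients $\varepsilon(\La(\mu,B))\det(B)^{\rho_n}$. For a periodic holomorphic function $f$ on $\HH_n$ put $f_\mu(\tau)=\sum_Bc_{\La(\mu,B)}(f)e(B\tau)$. Consider the normalized Petersson product
\[
\lambda_N(f)=\frac{(4\pi)^{t\rho_n}}{2\,\Gamma_t(\rho_n)}\sum_\mu\int f_\mu(\tau)\overline{h_\mu(\tau)}\det(\im\tau)^{\kappa-t-1}\,d\re\tau\,d\im\tau,
\]
taken over Siegel's fundamental domain. For $t=0$, put $\lambda_N(f)=\varepsilon(N)c_N(f)$.

The terms of $\mathcal P'_T$ are the translates of $e(v^tTv\,w)$, for $v\in\GL_n(\ZZ)$, by the cosets of the Siegel parabolic subgroup of $\Sp_{2t}(\ZZ)$, embedded in the lower right block. Hence the Fourier--Jacobi coefficient of index $N$ of $\mathcal P'_T$ is a sum of Jacobi Poincar\'e series, one for each primitive embedding of $N$ in $T$. Let $n_N(T)$ be the number of these embeddings. Unfolding gives
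\[
\lambda_N(\mathcal P'_T)=n_N(T)\,\varepsilon(T).
\]

We claim that $\lambda_N$ is integration against a measure of moderate total mass on a set $\Omega$ as above. Let $v=\left(\begin{smallmatrix}1&\mu\\0&1\end{smallmatrix}\right)$, so that $\La(\mu,B)$ has matrix $v^t\diag(N,B)v$. Then $f_\mu(\tau)$ is $e^{2\pi k\tr N}$ times a Fourier integral of $f$ over real translates of $v^{-1}\diag(ik1_r,\tau)v^{-t}$, the lower right block being fixed. These points lie in such a set $\Omega$. Moreover $\im\tau\ge c1_t$ on the fundamental domain, so
\[
\int|h_\mu|\det(\im\tau)^{\kappa-t-1}\le\sum_Be^{-\pi c\tr B}\det(B)^{\rho_n}\int_{y>0}e^{-\pi\tr By}\det(y)^{\kappa-t-1}dy\ll\frac{\Gamma_t(\rho_n)}{\pi^{t\rho_n}} .
\]
This proves the claim.

Let $G_\varepsilon\in\MM$ be obtained from $\sum_N\int K_w\,d\lambda_N(w)$ by taking real parts of coefficients. It depends linearly on $\varepsilon$. Its normalized coefficients are moderate, and vanish in rank less than $n$. In rank $n$ they equal $\sum_Nn_N(T)\varepsilon(T)$ up to a negligible error.

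\textbf{Third step: the exact lift.} The map $\varepsilon\mapsto(a_\La(G_\varepsilon))_{\La\in\mathcal L}$ is an endomorphism of $\mathcal J$. Since $\sum_Nn_N\ge1$ on $\mathcal L$, for large $k$ it sends vectors of norm $1$ to vectors of norm at least $1/2$. So it is invertible, and its inverse has norm at most $2$. Take $G=G_{\varepsilon'}$, where $\varepsilon'$ is the preimage of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modular} (ii)]
Start with $F$ as in Lemma~\ref{approx}. Let $\La\supseteq M$ have rank $n$, and suppose that $M$ is $n$-rigid. By \eqref{pos}, only overlattices of $M$ then contribute to \eqref{F0}, and its main term is $A_\phi(\La)$. In particular, $A_\phi(\La)$ depends only on the isometry class of $\La$.

For $n=r,\dots,g-1$ in turn, we modify $F$ so that $a_\La(F)=A_\phi(\La)$ for all $\La\supseteq M$ of rank $n$. Take for $\mathcal N$ the set of overlattices of $M$, and put $\varepsilon(\La)=A_\phi(\La)-a_\La(F)$. The function
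\[
\varpi_n\det(\La)^{\rho_n}\varepsilon(\La)=\sum_{M'}u(M')c_{\La+M'}(E)-c_\La(F)
\]
is a Jacobi function, and by the previous steps its right-hand side vanishes on degenerate lattices. So $\varepsilon\in\mathcal J$, and $\|\varepsilon\|$ is negligible. Add to $F$ the form given by Lemma~\ref{correct}. This does not affect lower ranks, and it preserves \eqref{F0}.

For $n=g$ take $\mathcal N=\{M\}$ and define $\varepsilon$ in the same way. It is a function of the isometry class, by Proposition~\ref{example} (iv) for odd $g$ and by rigidity for even $g$. Again $\varepsilon\in\mathcal J$, and $\|\varepsilon\|$ is moderate. After this last correction, the lattices of rank $g$ satisfy
\[
a_\La(F)=A_\phi(\La)>0\ \text{ if $M\subset\La$ primitively},\qquad a_\La(F)\ge1-o(1)\ \text{ otherwise}.
\]
Along $\La_j=\La(\mu^0,2^j1_s)$ we have $a_{\La_j}(F)\to0$. A limit point of the functionals $a_{\La_j}$ is positive on $E$ and zero on $F$. It is therefore not a non-negative combination of the $a_T$, and the cone is not closed.

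Now let $g$ be odd, and suppose that the closure is polyhedral. It is then spanned by finitely many points of the closure of $\{a_T\}$. Among them, those which vanish on $F$ are limit points, so they vanish on cusp forms by Hecke's estimate. Hence every cusp form $G$ satisfies $|c_T(G)|\ll_G|c_T(F)|$. By Proposition~\ref{example} (iv), the coefficient $c_{\La(\mu^0,2^jB)}(G)$ is then bounded in $j$, for each positive integer $B$.

By Lemma~\ref{correct} with $r=n=g$, we may choose $G$ with $c_{\La(\mu^0,1)}(G)\ne0$. Since $\mu^0$ is isotropic of order $2$, the component $h_{\mu^0}$ of $G$ is a non-zero elliptic cusp form of weight $\kappa$ with character, of level twice an odd number. By Atkin--Lehner theory and Deligne's theorem, the eigenvalues of the Hecke operator $U_2$ on this space have absolute value $2^{\kappa/2-1}$ or $2^{(\kappa-1)/2}$. So the sequence $U_2^jh_{\mu^0}$ is unbounded, a contradiction.
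\end{proof}

\section{The cones of special cycles}\label{sec7}

To transfer Theorem~\ref{modular} (ii) to $X$ we need the following standard consequence of the doubling method, as used in \cite{BF,BZ}.

\begin{lemma}\label{inj}
If $b>4g$, then the map $\psi_X$ of \eqref{psi} is injective.
\end{lemma}

\begin{proof}
Let $\Theta(\tau)$ be the Kudla--Millson theta function of genus $g$. It is a closed $(g,g)$-form whose class is the generating series of the cohomology classes of the $\psi_X(c_T)$; see \cite{KM}. In our range it is square integrable, and $H^{2g}_{(2)}(X)\to H^{2g}(X)$ is an isomorphism; see \cite{BF,BZ}. Hence integration against $\Theta(\tau')\wedge\omega^{b-2g}$ defines a linear form on $H^{2g}(X)$. By the Siegel--Weil formula \cite[\S4]{Ku},
\[
\int_X\Theta(\tau)\wedge\Theta(\tau')\wedge\omega^{b-2g}=c\,E_{2g}(\diag(\tau,\tau')),\qquad c\ne0,
\]
where $E_{2g}$ is the Eisenstein series of genus $2g$ and weight $k$. So $\ker\psi_X$ annihilates $E_{2g}(\diag(\cdot,\tau'))$ for every $\tau'$.

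By the pullback formula of Garrett and B\"ocherer \cite{Ga,Bo}, for $k>2g+1$ the tensor $E_{2g}(\diag(\tau,\tau'))$ is diagonal in a basis of $\MM$ made of Klingen Eisenstein series of Hecke eigenforms. Its diagonal entries are non-zero multiples of standard $L$-values in the range of absolute convergence, so they do not vanish. Hence the forms $E_{2g}(\diag(\cdot,\tau'))$ span $\MM\otimes\mathbb C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The weight $k=1+b/2$ is even, and $k>2g$ is equivalent to $b>4g-2$. Part (i) follows from Theorem~\ref{modular} (i) by applying $\psi_X$. Part (ii) follows from Theorem~\ref{modular} (ii) and Lemma~\ref{inj}.
\end{proof}

\section{Further generalizations}\label{sec8}

Let now $L$ be an even lattice of signature $(b,2)$, and let $X$ arise from a subgroup of finite index in the discriminant kernel of $\mathrm O^+(L)$. The special cycles $Z(T,\delta)$ of codimension $g$ are indexed by $\delta\in(L^\vee/L)^g$ and by $T>0$ with $T-q(\delta)$ half-integral.

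\begin{thm}\label{general}
Suppose that $L$ is the orthogonal complement of a primitive non-degenerate sublattice $K$ of rank $\ell$ in an even unimodular lattice $\widetilde L$. If $g+\ell\le6$ and $b>\max(4g-2,\,2g+\ell)$, then the cycles $Z(T,\delta)$ span a polyhedral cone in $\CH^g(X)\otimes\QQ$.
\end{thm}

\begin{proof}
We repeat the proof of Theorem~\ref{modular} (i) with lattices containing $K$. Put $k=1+b/2$ and $k'=k+\ell/2$. Then $\widetilde L\otimes\ZZ_p\cong U^{k'}$, and we form all Siegel series with $k'$ in place of $k$. The hypotheses say that $k>2g$ and $k'>g+\ell+1$.

The gluing in $\widetilde L$ identifies $L^\vee/L$ with $K^\vee/K$. To $(T,\delta)$ attach the even lattice $\La$ of rank $g+\ell$ generated in $K_\QQ\perp(\QQ^g,T)$ by $K$ and the vectors $(\delta_i,\mathbf e_i)$. By \cite{BR}, a real linear form on the Chow group sends the generating series of special cycles to a modular form $F$ of weight $k$ for the Weil representation of $L$. Its coefficients $c_\La(F)$ depend only on the quotient of $\La$ by its radical, together with the embedding of $K$. They vanish unless $K$ is primitive in that quotient. Accordingly, we put $c_\La=0$ whenever $K$ is not primitive in $\La$.

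Let $E$ be the vector-valued Eisenstein series attached to the zero class. Its coefficients have the same two properties, and are given by the local densities of the cosets $\delta+L^g$. The local representations of $T$ by this coset correspond to the maps $\La\to\widetilde L\otimes\ZZ_p$ which preserve $q$ and extend the inclusion of $K$. All primitive embeddings of $K$ are locally equivalent. So, dividing by $\det(T)^{\rho_g}$ and by a constant, we may normalize $a_\La(E)=\alpha(\La;K)$, and likewise in lower rank. These numbers lie between two positive constants.

Since $k>2g$, the modular forms of weight $k\in\frac12\ZZ$ for a principal congruence subgroup are spanned by cusp forms and Klingen Eisenstein series at all cusps \cite[\S27]{Sh}. They are thus spanned by the $\Sp_{2g}(\ZZ)$-translates of the series $K_w$ of that subgroup. The terms of these series are those of Lemma~\ref{exp} times roots of unity, so the lemma applies to each component of $F$. The proof of Lemma~\ref{abel} uses only that the $h_\mu$ transform under a representation with finite image.

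Proposition~\ref{asym} now holds with the same proof, for lattices $M$ containing $K$ primitively. Here $\phi_F(N)=c_N^*(F)/c_N^*(E)$ if $K$ is primitive in $N$, and $\phi_F(N)=0$ otherwise. In particular, the function $A_S$ of Section~\ref{sec5} vanishes on tuples in which $K$ is not primitive. On the other tuples it is non-negative by approximation, as before. Theorem~\ref{local} applies in rank $g+\ell\le6$, and the rest of Section~\ref{sec5} is unchanged. We conclude by applying Lemma~\ref{gap} to the normalized cycles, in their real span.
\end{proof}

For K3 surfaces of degree $2d$ we have $\widetilde L=U^3\perp E_8^2$, $\ell=1$ and $b=19$. This proves Theorem~\ref{K3}.

\end{document}
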